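# Local Minimum-Cost Flow in Almost-Linear Time via Adaptive Regularization

Claude

*Autonomous unpublished manuscript*

## Abstract

In a local flow problem, N units of mass are placed on a few vertices of a huge graph, and every vertex can absorb mass equal to its degree. The solution has size O(N), but its location is unknown. We compute an exact maximum flow, minimum-cost flow or convex-cost flow for such instances in deterministic time N^{1+o(1)}, even in directed graphs. The previous bound for exact local maximum flow was Õ(N^{3/2}) (Orecchia and Zhu, 2014).

For positive costs we also remove the absorption assumption: minimum-cost flow can be solved in time almost linear in the volume of the support of its least dual solution. This gives a strongly local, almost-linear algorithm for p-norm flow diffusion for every fixed rational p > 1. Up to the N^{o(1)} factor, it answers a question of Chen, Peng and Wang.

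The main idea is to run the adaptive regularization of Axiotis and Sviridenko inside an interior point method.

## 1. Introduction

### 1.1 The problem

A *network* is a finite directed multigraph on V ∪ {t} with no arc leaving t. Vertices have integer supplies b_v ≥ 0, with total B ≥ 1. An arc e has an integer capacity u_e ≥ 0 and integer marginal costs

0 ≤ c_e(1) ≤ … ≤ c_e(u_e).

Its cost function h_e has h_e(0) = 0 and slope c_e(k) on [k−1, k]. The arc is *linear* if c_e is constant, and *free* if c_e = 0.

A *flow* is a vector 0 ≤ f ≤ u with net outflow b_v at every v ∈ V. We assume that a flow exists. Let OPT be the minimum of h(f) = Σ h_e(f_e) over flows.

The first arc in the adjacency list of v is its *sink arc* (v,t), possibly of capacity zero. Let d(v) ≥ 1 be the out-degree of v, and let vol(S) = Σ_{v∈S} d(v).

An algorithm receives the list of sources. It may query a degree, an entry of an adjacency list, a capacity or a marginal cost. Time counts queries and arithmetic operations, and outputs are sparse vectors. A known integer W ≥ 2 bounds B and the marginal costs. We write

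Ô(N) = N^{1+o(1)} (log W)^{O(1)}.

The dual variables are vertex potentials. There is a least nonnegative optimal potential, denoted y\* (see Section 2).

### 1.2 Results

All our algorithms are deterministic.

**Theorem 1 (local flow).** Suppose we are given σ > 0 and a set K ⊇ supp b such that every v ∉ K has a free sink arc of capacity at least σd(v). Let N ≥ 2 be an integer with N ≥ vol(K) + B/σ. Then an optimal integral flow and y\* can be computed in time Ô(N).

The output can have size Ω(N), so the exponent is optimal.

**Theorem 2 (output-sensitive flow).** Suppose that the sink arcs are free, with arbitrary capacities, and that all other marginal costs are at least 1. Let ν = |supp b| + vol(supp y\*). Then an optimal integral flow and y\* can be computed in time Ô(ν), without knowing ν.

For one unit of flow from s to t, supp y\* is the open ball of radius dist(s,t) around s, which Dijkstra's algorithm scans. Theorem 2 extends this locality to flows of any value.

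For an arc e = (v,w), write ∇_e x = x_v − x_w, with x_t = 0.

**Theorem 3 (diffusions).** Fix a rational q > 1. Given rational arc weights ω_e > 0 and a rational vector β whose positive entries are listed, let

$$F(x)=\frac1q\sum_e \omega_e\big((\nabla_e x)^+\big)^q-\beta^\top x,\qquad x\ge 0 .$$

Let x\* be a minimizer with support S\*, and let d(v) be one plus the out-degree of v. Let W bound the numerators and denominators of the data, max x\*, and vol(S\*). Then in time Ô(1 + vol(S\*)) we can compute x with 0 ≤ x ≤ x\* and F(x) ≤ F(x\*) + 1/W.

An undirected edge is modelled by two opposite arcs. Theorem 3 then covers the dual of p-norm flow diffusion [FWY20], where 1/p + 1/q = 1. It also covers ℓ₁-regularized PageRank [F+19].

### 1.3 Previous work

Minimum-cost flow on a whole m-arc graph takes time m^{1+o(1)} [C+22, B+23]. This does not localize directly, because re-solving after each newly discovered vertex takes quadratic time. The table lists the best local bounds known to me. The last column omits logarithms of the numerical data.

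| Problem | Previous bound | This paper |
|---|---|---|
| Local maximum flow and cut improvement | Õ(N^{3/2}) exactly, or Õ(N/Φ) approximately, where Φ is the output conductance [OZ14] | N^{1+o(1)}, exactly |
| Local minimum-cost flow | no subquadratic bound | N^{1+o(1)} |
| Local directed cut of size below k and volume ν | O(k²ν) randomized [F+20]; Õ(kν^{3/2}) deterministic, stated for vertex cuts [NSY19] | (kν)^{1+o(1)} |
| p-norm flow diffusion | polynomial; O(N³ d_max² log(1/ε)) for p = 2 [FWY20] | vol(S\*)^{1+o(1)} |
| ℓ₁-regularized PageRank with teleportation α and penalty ρ | Õ(min{ρ^{-2}, ρ^{-1}α^{-1/2}}) [WY26, CWY26, Z26] | vol(S\*)^{1+o(1)}, where vol(S\*) = O(1/ρ) |

Bounds of the types N/Φ and k²ν are still used in recent work [CMT26, ALLS26].

Chen, Peng and Wang [CPW21] solved 2-norm flow diffusion in global time Õ(m). They asked for efficient algorithms for general p, and for strongly local algorithms with nearly linear dependence on the output size.

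Li, Xu, Yang and Zhou [LXYZ26] recently computed personalized PageRank to degree-normalized error ε in expected work ε^{-1-o(1)}, independent of α. Their algorithm is for unweighted undirected graphs and is built on idealized exact linear-system solves. The removal of α from PageRank computation is therefore theirs. In the quadratic case, Theorem 3 adds weights, determinism, and a bound in terms of the actual support, which can be far smaller than 1/ρ. Their result does not cover capacities, directions, linear costs or p ≠ 2.

### 1.4 The idea

Axiotis and Sviridenko [AS22], refining [AS21], obtain sparse solutions as follows. They penalize every coordinate and run a descent method on the penalized objective. They then withdraw the penalty where the iterate has large mass despite it. Withdrawing a penalty is itself progress on the penalized objective, as in Case 2 of the proof of their Theorem 1.1.

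Here the object that must stay sparse is the set of explored vertices. As in [OZ14], we explore a vertex when its sink fills up. An interior point method moves flow non-monotonically, however, so a sink can fill and later empty. Conservation of mass then no longer bounds the explored volume.

We therefore penalize absorption at unexplored vertices, and withdraw the penalty when the vertex is explored. The released penalty pays for the barrier terms of all newly revealed arcs, with a surplus. A single potential then bounds both the number of steps and the explored volume. Our penalty is linear rather than quadratic, so that its cost to a comparison flow depends only on the total supply.

## 2. Preliminaries

### 2.1 Duality

Let h_e^\*(s) = max_{0≤k≤u_e}(sk − h_e(k)). This function is convex, nondecreasing, and zero for s ≤ 0. The dual objective is

$$D(y)=b^\top y-\sum_e h_e^*(\nabla_e y).$$

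By linear programming duality, max D = OPT. A flow f and a potential y are both optimal exactly when

$$c_e(\lceil f_e\rceil)\le\nabla_e y\le c_e(\lfloor f_e\rfloor+1)\quad\text{for all }e, \tag{1}$$

where c_e(0) = −∞ and c_e(u_e+1) = +∞.

We have D(y⁺) ≥ D(y). Convexity of each h_e^\* makes D supermodular:

D(y∧y′) + D(y∨y′) ≥ D(y) + D(y′).

Hence a least nonnegative optimal potential y\* exists. It is integral, being the least solution of integer difference constraints. Moreover max y\* ≤ W·|supp y\*|, because a gap larger than W between consecutive values could be shrunk without violating (1).

Some optimal flow is acyclic, and so carries at most B on each arc. Truncating capacities to 2B therefore changes neither OPT nor the optimal potentials. We do this whenever convenient.

### 2.2 Two cited tools

**Fact A** ([B+23], with the reductions in [C+22]). On an explicit graph with m arcs and integer data bounded by W, an optimal integral linear-cost flow can be computed deterministically in time Ô(m). The same holds for single-source shortest paths with negative lengths and no negative cycle.

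The second tool is the dynamic minimum-ratio cycle solver of Chen, Kyng, Liu, Meierhans and Probst Gutenberg [C+24, Section 3]; see also [KMPS26]. We state it with its quality, step-size and accuracy parameters fixed. Write ‖Δ‖_ℓ = Σ ℓ_e|Δ_e|. Circulations may have either sign on each arc.

**Fact B.** There is κ = m^{-o(1)} in (0,1] such that the following holds with ε = κ/20. Consider a graph with at most m arcs, carrying a real vector f, gradients ḡ and positive lengths ℓ̄. Assume that |ḡ_e|, ℓ̄_e and 1/ℓ̄_e are at most m^{O(1)}. A deterministic data structure supports inserting an arc with f_e = 0, resetting the gradient and length of an arc, and an operation **Step**. A Step does one of two things.

* It certifies that ḡᵀΔ ≥ −¼‖Δ‖_ℓ̄ for every circulation Δ.
* It adds to f a circulation Δ with ḡᵀΔ = −κε and ‖Δ‖_ℓ̄ ≤ ε. It then reports a set of arcs with their flow values. This set includes every arc whose flow has changed by more than ε/ℓ̄_e since its data were last set.

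Initialization and reading out f take time m^{1+o(1)}. Each operation, including its reports, takes amortized time m^{o(1)}.

### 2.3 Four lemmas

**Lemma 4 (comparison).** Let D̄ be supermodular with maximizer ȳ, and let y maximize D. If D̄ − D is no larger at y∧ȳ than at y, then y∧ȳ maximizes D.

*Proof.* We have D̄(y∧ȳ) ≥ D̄(y) + D̄(ȳ) − D̄(y∨ȳ) ≥ D̄(y). Subtract D̄ − D. ∎

**Lemma 5 (recovering y\*).** Suppose we are given an optimal integral flow f and a set Z outside which all sink arcs are free and unsaturated. Then supp y\* ⊆ Z, and y\* can be computed in time Ô(vol(Z) + |supp f|).

*Proof.* By (1), y\* vanishes outside Z. Fix those values. Among the constraints (1), only those of arcs that have tail in Z or carry flow are not implied by y ≥ 0. The least nonnegative solution of these difference constraints is found by one shortest-path computation. ∎

In the setting of Theorem 1, let Z_f be the union of K and the vertices whose sink arcs f saturates. Then vol(Z_f) ≤ vol(K) + B/σ ≤ N. So it suffices to find an optimal flow.

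**Lemma 6 (rounding).** Let f be supported on a set of m arcs, have net outflows b, and satisfy −δ ≤ f ≤ u + δ, where mδ ≤ ½. Extend each h_e linearly beyond [0,u_e] with slopes in [0,W]. Then some integral flow on the same arcs costs at most h(f) + 2m²Wδ.

*Proof.* By total unimodularity, f is the mean of a random integral vector f′ with net outflows b and f′_e ∈ {⌊f_e⌋, ⌈f_e⌉}. This vector violates a bound with probability at most mδ. The variable h(f′) − h(f) has mean zero and absolute value at most mW. Its mean conditioned on feasibility is therefore at most 2m²Wδ. ∎

In the setting of Theorem 1, let U ⊇ K. The *frontier* ∂U is the set of out-neighbours of U in V∖U. Let H_U consist of all arcs with tail in U, together with the sink arcs of ∂U. It has at most 2vol(U) arcs. Let R_U be H_U with the upper bounds on the frontier sink arcs removed.

**Lemma 7 (truncation).** OPT(R_U) ≤ OPT.

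*Proof.* Decompose an acyclic optimal flow into paths to t. At the first vertex of a path in V∖U, divert the path into that vertex's free sink arc. The flow on arcs with tail in U does not increase, and each h_e is nondecreasing. ∎

## 3. The adaptively regularized interior point method

Call a network *padded* if every source v has an additional linear arc to t of capacity b_v.

**Proposition 8.** In the setting of Theorem 1, suppose that the network is padded and linear, and that W ≤ N^{O(1)}. In time N^{1+o(1)} we can find a set U ⊇ K with vol(U) = O(N log(NW)), and an optimal integral flow supported in H_U.

We use minimum-ratio cycle steps as in [C+22]. We also relax the bounds slightly so that arcs can be inserted with zero flow, as in [BLS23, C+24].

### 3.1 The potential

Truncate all capacities to 2B. Choose an integer Λ = O(log(NW)) such that, with m = 18ΛN, we have Λ ≥ 1 + log₂(256m³W²). Set

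$$\delta=\frac1{64m^3W},\qquad \lambda=\frac{64\Lambda}{\sigma},\qquad \varphi(s)=\ln\frac{4W}{s}+\frac{\delta}{s}.$$

Since σ ≥ B/N ≥ 1/N, we have

δ ≤ σ,  λδ ≤ 1,  λB ≤ 64ΛN.

The function φ is decreasing, is nonnegative on (0,4W], and satisfies φ(δ) ≤ Λ.

The algorithm maintains an explored set U, a parameter μ > 0, and a vector f on the arcs of R_U with net outflows b. Write z_v for the value of f on the sink arc of v.

Every arc has a lower *slack* f_e + δ. Every arc with tail in U also has an upper slack u_e + δ − f_e. There are at most 3vol(U) slacks. Define

$$\Psi=\frac{c^\top f-\mathrm{OPT}}{\mu}\;+\;\lambda\sum_{v\in\partial U}(z_v+\delta)\;+\;\sum_{\text{slacks }s}\varphi(s).$$

The middle term is the adaptive regularizer. The value OPT is used only in the analysis.

Let g_e = ∂Ψ/∂f_e. Let ℓ_e be the sum of |φ′(s)| = 1/s + δ/s² over the slacks of e.

### 3.2 The algorithm

To *explore* v ∈ ∂U, add v to U and insert the new arcs of R_U with zero flow and their current gradients and lengths. The sink arc of v thereby loses its regularization term and gains an upper slack.

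To *refresh* an arc e, first check whether it is the sink arc of a frontier vertex v with z_v ≥ σd(v)/2. If so, explore v. In either case, then store the current values of f_e, g_e, ℓ_e as f̄_e, ḡ_e, ℓ̄_e.

1. Start with U = K and μ = W², and send all supply along the padding arcs.
2. Run a *phase*. Refresh all arcs and initialize the structure of Fact B. Repeatedly call Step and refresh the reported arcs, until Step returns its certificate.
3. If μ > 1/(16m), halve μ and return to step 2.
4. Otherwise solve H_U exactly, using Fact A.

Undiscovered vertices are represented in the data structure by O(m) isolated placeholders. We always have μ > 1/(32m), and μ is halved at most Λ times.

### 3.3 Analysis

We maintain the following invariant, which holds initially.

**(I)** All slacks are positive, R_U has at most m arcs, and z_v ≤ min{σd(v), 2B} for every v ∈ ∂U.

**Claim 1.** Under (I), the first term of Ψ is at least −1, and all its other terms are nonnegative.

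*Proof.* By (I), f violates the true bounds by at most δ. Lemma 6 gives OPT ≤ cᵀf + 1/(32m) ≤ cᵀf + μ. All slacks lie in (0,4W]. ∎

**Claim 2.** A Step that changes f preserves (I) and decreases Ψ by at least κε/2.

*Proof.* Before the Step, ℓ̄_e|f_e − f̄_e| ≤ ε for all e. On the segment from f to f + Δ, this quantity is at most 2ε ≤ 1/10.

Since ℓ̄_e is at least the reciprocal of each stored slack of e, every slack stays within a factor 1 ± 2ε of its stored value. So each |φ′(s)| stays within a factor 1 ± 6ε of its stored value. On the whole segment, therefore,

$$|g_e-\bar g_e|\le 6\varepsilon\bar\ell_e,\qquad \ell_e\ge(1-6\varepsilon)\bar\ell_e. \tag{2}$$

Integrating along the segment, Ψ changes by at most −κε + 6ε² ≤ −κε/2.

The slacks remain positive. A frontier vertex has stored sink flow below σd(v)/2, so after the Step

z_v ≤ 0.55σd(v) + 0.1δ ≤ σd(v).

Finally, the total flow into t is B and every arc carries more than −δ. Hence z_v ≤ B + mδ ≤ 2B. ∎

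**Claim 3 (unregularizing pays for exploring).** Exploring v decreases Ψ by at least 28Λd(v).

*Proof.* The regularization term that is removed is at least λσd(v)/2 = 32Λd(v).

At most 3d(v) slacks are created, and each is at least δ. For the new upper slack of the sink arc of v, this follows from (I). These slacks add at most 3Λd(v). At most d(v) vertices join the frontier, each adding λδ ≤ 1. ∎

**Claim 4.** At the end of a phase,

$$\frac{c^\top f-\mathrm{OPT}}{\mu}\le 64\Lambda N+13\,\mathrm{vol}(U). \tag{3}$$

*Proof.* The bounds (2) hold at the current f, and 6ε ≤ 0.3. With the certificate, they give gᵀΔ ≥ −0.55‖Δ‖_ℓ̄ ≥ −‖Δ‖_ℓ for every circulation Δ.

By Lemma 7, R_U has a flow f° with cᵀf° ≤ OPT. Its slacks s° are all at least δ. Taking Δ = f° − f and rearranging,

$$\frac{c^\top(f-f^\circ)}{\mu}+\lambda\sum_{v\in\partial U}(z_v-z_v^\circ)\le\sum_s|\varphi'(s)|\,\big(s-s^\circ+|s-s^\circ|\big).$$

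A summand on the right vanishes unless s > s° ≥ δ. In that case it is at most 2s|φ′(s)| ≤ 4. So the right side is at most 12vol(U).

Now use Σ z°_v ≤ B, z_v > −δ, λB ≤ 64ΛN and λδ ≤ 1. ∎

*Proof of Proposition 8.* Initially cᵀf ≤ W² and all slacks are at least δ, so Ψ ≤ 5Λvol(K). Halving μ increases Ψ by exactly the left side of (3).

Consider any moment up to which (I) has held, and let T be the number of Steps that have changed f. Since U only grows, the four claims give

$$-1\le\Psi\le 5\Lambda\,\mathrm{vol}(K)+\Lambda\big(64\Lambda N+13\,\mathrm{vol}(U)\big)-28\Lambda\,\mathrm{vol}(U\setminus K)-\frac{T\kappa\varepsilon}{2}.$$

Using vol(K) ≤ N and Λ ≥ 4, we obtain

$$(\Psi+1)+15\Lambda\,\mathrm{vol}(U)+\frac{T\kappa\varepsilon}{2}\le 75\Lambda^2N. \tag{4}$$

In particular, vol(U) ≤ 5ΛN.

The next vertex to be explored satisfies σd(v)/2 ≤ z_v ≤ 2B, so d(v) ≤ 4N. After it is explored, R_U has at most 2(5ΛN + 4N) ≤ m arcs. Exploration also preserves the other parts of (I). By induction, (I) and (4) hold throughout.

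By (4) and Claim 1, every slack satisfies δ/s ≤ 75Λ²N. So all gradients, lengths and inverse lengths are polynomially bounded, as Fact B requires.

Inequality (4) also gives T = O(Λ²N/κ²) = N^{1+o(1)}. There are at most Λ + 1 initializations and m insertions. The total time is therefore N^{1+o(1)}.

After the last phase, (3) gives cᵀf − OPT ≤ 129ΛN/(16m) < ½. By Lemma 6, H_U contains an integral flow of cost less than OPT + 1. That flow is optimal, so step 4 returns an optimal flow of the whole network. ∎

## 4. Proof of Theorem 1

We remove the restrictions of Proposition 8 by scaling. The reductions must keep costs nonnegative and must never scan the whole graph. Modified arc data are always computed on demand.

**Padding.** Give each source a padding arc of cost NW + 1. We claim that no optimal flow f uses one.

Suppose f uses the padding arc at s. Comparing f with a flow of the original network gives a simple residual path from s to t that avoids padding arcs. If this path meets V∖Z_f, stop at the first such vertex and finish along its free sink arc. The resulting path has marginal cost at most |Z_f|W ≤ NW. Rerouting along it improves f, a contradiction.

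Padding at most doubles N and replaces W by NW + 1. From now on the network is padded.

**Step 1: arbitrary linear costs, with B ≤ N^{O(1)}.** We solve the instances with costs ⌊c/2^i⌋ for decreasing i, each by one call to Proposition 8. In the first round all costs are zero.

In a later round, let c be the current costs and f the optimal flow of the previous round. Let y be twice the previous least potential, computed by Lemma 5. Put k = |supp f| and ĉ_e = c_e − ∇_e y.

By (1), under ĉ every forward residual arc of f has cost at least 0. Each of the k backward residual arcs has cost at least −1. Call e *rigid* if |ĉ_e| > k. A simple residual cycle through a rigid arc has positive cost. By cycle decomposition, every optimal flow agrees with f on the rigid arcs.

The same argument applies if each rigid ĉ_e is replaced by any number of the same sign and absolute value greater than k. Such a replacement therefore preserves the set of optimal flows. So does adding potential differences to the costs.

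Sort the values of y, including 0, and shrink every gap larger than k+1 to k+1. Call the resulting potential ỹ. Let r_e be ĉ_e clipped to [−k−1, k+1], and put

$$\tilde c_e=\max\{0,\ r_e+\nabla_e\tilde y\}.$$

We claim that r_e + ∇_e ỹ < 0 is possible only if ĉ_e > k+1. Otherwise r_e ≥ ĉ_e ≥ −∇_e y, and hence ∇_e ỹ < ∇_e y. Then e descends across a shrunken gap, so ∇_e ỹ ≥ k+1 ≥ −r_e, a contradiction.

Thus c̃ − ∇ỹ is a replacement of the permitted kind, and c̃ has the same optimal flows as c. Also 0 ≤ c̃ ≤ (k+1)(N+1), and sink arcs outside K ∪ supp y remain free.

Apply Proposition 8 with the set K ∪ supp y and size bound 2N. The new flow has O(N log(Nk)) nonzero entries, so k stays O(N log N) in all rounds. The total time is Ô(N). The final flow lies in some H_U with vol(U) = O(N log N).

**Step 2: arbitrary linear instances.** Let θ = ⌊σ/(CN²)⌋ for a large constant C. If θ ≤ 1, then B = O(N³) and Step 1 applies.

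Otherwise, round all capacities and supplies down to multiples of θ. The network remains padded, and sinks outside K keep capacity at least σd(v)/2. In units of θ, the total supply is O(N³). Step 1 gives an optimal flow f of the rounded network in some H_U. (If all supplies round to zero, take f = 0 and U = K.)

Let Z = U ∪ {v : z_v ≥ σd(v)/2}. Then vol(Z) ≤ vol(U) + 2N ≤ CN²/4. By Lemma 7, f is optimal for the rounded version of R_Z.

For the analysis, restore the capacities of R_Z and then its supplies, one unit at a time. After each unit, optimality is restored by augmenting at most one unit along a cheapest cycle or path. Hence R_Z has an optimal flow that differs from f by at most 2θvol(Z) ≤ σ/2 on each arc.

This flow respects the sink capacities on ∂Z. By Lemma 7, it is optimal for the whole network. So it suffices to solve H_Z by Fact A.

**Step 3: convex costs.** We use geometric piecewise-linear approximation, in the spirit of the iterative refinement in [CPW21]. Start with the flow on the padding arcs.

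Given an integral flow f, break [0,u_e] at f_e and at the points f_e ± 2^i for i ≥ 0. On each piece, use the marginal cost of its unit interval farthest from f_e. This defines a convex function h̃_e with nonnegative integer slopes.

The slope of h̃_e at f_e + s lies between the slopes of h_e at f_e + s and at f_e + 2s. Here h_e is taken to be +∞ outside its domain. Integrating, for every flow f′,

$$h(f')-h(f)\le\tilde h(f')-\tilde h(f),\qquad \tilde h\Big(\frac{f+f'}2\Big)-\tilde h(f)\le\frac{h(f')-h(f)}2 .$$

Apply the first inequality to a minimizer of h̃ and the second to a minimizer of h. It follows that replacing f by a minimizer of h̃ at least halves h(f) − OPT.

After truncating capacities, each h̃_e is represented by L = O(log W) parallel linear arcs, some possibly of capacity zero. Free sink arcs and padding arcs are left as they are. Step 2 applies with σ/L in place of σ and LN in place of N.

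After O(log W) rounds the integer gap h(f) − OPT is zero. Lemma 5, applied to the original network, then gives y\*. ∎

## 5. Proof of Theorem 2

We add artificial sinks so that Theorem 1 applies, and shrink them geometrically. Continuation in a regularization parameter is also used for PageRank in [Z26]. A comparison argument keeps every intermediate optimum inside one fixed small set.

**Splitting vertices.** Form a network J₀ by splitting each v into v and v′.

* The vertex v keeps its supply, its incoming arcs and its old sink arc.
* A *link* (v,v′) has cost 1 and capacity 2B.
* The other arcs out of v now leave v′, with their marginal costs reduced by 1.

Optimal flows of the original network are acyclic, because its cycles have positive cost. So the two networks have the same optimal flows, and these never saturate a link.

An optimal potential of J₀ thus has y_v − y_{v′} ≤ 1, with equality when the link is used. Adding this to (1) for the arcs out of v′ shows that its restriction to V is optimal for the original network.

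For a power of two σ, let J_σ be J₀ with a free *relief arc* from every vertex x ≠ t to t. Its capacity is σd(x), where d(x) is the out-degree in J_σ. Relief arcs serve as the sink arcs of J_σ. When σ < 1, we measure flow in units of σ, which leaves the potentials unchanged. The dual objectives satisfy

$$D_\sigma(y)=D_0(y)-\sigma\sum_x d(x)\,y_x^+ . \tag{5}$$

Let S = supp y\*. Let A consist of the sources, the set S, and the out-neighbours of S in V. Put X = A ∪ {v′ : v ∈ S}. Then |A| ≤ ν, and vol(X) ≤ 4ν in J_σ. Define

* ȳ_v = y\*_v for v ∈ A,
* ȳ_{v′} = y\*_v − 1 for v ∈ S,
* ȳ = −1 on all other vertices except t.

By integrality, ȳ ≥ 0 on X.

**Lemma 9.** For every σ > 0, every optimal flow of J_σ touches only X ∪ {t}. The least nonnegative optimal potential y^σ of J_σ satisfies y^σ ≤ ȳ⁺.

*Proof.* We first check that ȳ is optimal for J₀. Take an optimal flow of the original network. By (1), it uses no non-sink arc with tail outside S. So in J₀ it touches only X ∪ {t}.

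Arcs with tail outside X are then empty and have ∇_e ȳ ≤ 0. Links out of A have ∇_e ȳ = 1. All remaining arcs inherit (1) from y\*. Hence ȳ is optimal for J₀.

By (5) and Lemma 4, p = y^σ ∧ ȳ is optimal for J_σ. So is p⁺, and therefore y^σ ≤ p⁺ ≤ ȳ⁺.

The potential p is nonnegative on X ∪ {t} and equals −1 elsewhere. By (1), an optimal flow sends nothing from the outside into X ∪ {t}. There is no supply outside X, so no flow enters the outside either.

What remains outside is a circulation. Every cycle there contains a link, and that link is empty by (1). So the circulation is zero. ∎

**Halving σ.** Start with the least power of two σ ≥ B. Sending each supply along its own relief arc is optimal, with potential zero.

Suppose we have an optimal flow f and the least potential y of J_{2σ}. Let K ⊆ X be the set of vertices other than t that f touches. It contains supp y, because a positive potential forces a saturated relief arc.

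Lower each relief flow to at most σd(x), and call the removed amount b′_x. Condition (1) now holds for J_σ. The vector b′ is supported in K and has total at most σvol(X).

Form the residual network with supplies b′ and marginal costs reduced by ∇y, omitting the arcs out of t. It has the following properties.

* Its marginal costs are nonnegative and nondecreasing, by (1) and convexity. They are O(νW), by Lemma 9.
* It is feasible, because J_σ is.
* A vertex x ∉ K has no backward arcs, and has a free relief arc of capacity σd(x).
* The volume of K, including backward arcs, is at most 2vol(X).

If b′ ≠ 0, Theorem 1 applies with N = O(ν). It returns an optimal residual flow f′ and an optimal potential y′ ≥ 0.

Augment by f′. The resulting flow and the potential y + y′ satisfy (1) in J_σ. For the omitted arcs out of t, this holds because y′ ≥ 0.

The new flow is therefore optimal, and by Lemma 9 it stays inside X ∪ {t}. Lemma 5 recovers y^σ, with Z the set of vertices whose relief arcs are saturated. One halving thus takes time Ô(ν).

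**Stopping.** Let k ≤ 4ν be the volume of the vertices other than t that the current flow touches. Stop when 4σk³W ≤ 1. This happens after O(log(νW)) halvings.

Regard the relief arcs as having capacity zero, and apply Lemma 6 in the original units with m = k and δ = σk. This gives OPT ≤ OPT(J_σ) + ½. Hence

D₀(y^σ) ≥ D_σ(y^σ) ≥ OPT − ½.

Since D₀(y^σ) is an integer, y^σ is optimal for J₀. Its restriction to V is optimal, nonnegative and at most y\*. So it equals y\*.

We now know S. Every optimal flow uses only the arcs with tail in S and the sink arcs of A. These form an explicit network with O(ν) arcs. Theorem 1 solves it, with K its whole vertex set. ∎

## 6. Proof of Theorem 3

We discretize in a way that can only lower the potentials.

Let ψ_e(s) = ω_e(s⁺)^q/q and η = 1/(6W³). Choose a rational ξ = W^{-O(1)} such that ψ_e′(s) − ψ_e′(s−ξ) ≤ η for all e and all s ≤ W. This is possible because q is fixed.

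Give each arc capacity ⌈W^q/η⌉ + 1 and marginal costs

$$c_e(k)=\min\{j\in\mathbb Z:\ \psi_e'(j\xi)\ge k\eta\}.$$

These are integers between 1 and W^{O(1)}. Since q is rational, each can be found exactly by binary search.

For s ≤ W, the right derivative of h_e^\* at s/ξ is k_e(s) = ⌊ψ_e′(ξ⌊s/ξ⌋)/η⌋. Therefore

$$\psi_e'(s)-2\eta\le\eta\,k_e(s)\le\psi_e'(s). \tag{6}$$

Let β̂_v = ⌊β_v/η⌋ − 2d(v). Give v supply (β̂_v)⁺ and a free sink arc of capacity (−β̂_v)⁺. For y ≥ 0, the dual objective of this network is

D(y) = β̂ᵀy − Σ h_e^\*(∇_e y),

where the sum is over the original arcs.

**Support.** Optimality of x\* implies that the arc values ψ_e′(∇_e x\*) have net outflow at least β_v at every v. In particular, every vertex with β_v > 0 lies in S\*.

Let β̄ be the vector of net outflows of the arc values k_e(∇_e x\*). By (6), β̄ ≥ β̂. The concave supermodular function

D̄(y) = β̄ᵀy − Σ h_e^\*(∇_e y)

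has supergradient zero at ȳ = x\*/ξ, so ȳ maximizes it.

On y ≥ 0, the difference D̄ − D = (β̄ − β̂)ᵀy is nonnegative and nondecreasing. Since D(y) ≤ D(y⁺), the function D is bounded above, and so the network is feasible. Lemma 4 gives y\* ≤ ȳ.

Theorem 2 therefore computes x = ξy\* ≤ x\* in time Ô(1 + vol(S\*)). If there is no supply, then simply y\* = 0.

**Accuracy.** Integrate (6) and use 0 ≤ β_v − ηβ̂_v ≤ 3ηd(v). For every x′ with 0 ≤ x′ ≤ x\*, the arc errors and the vertex errors have opposite signs, and

$$|F(x')+\eta\xi D(x'/\xi)|\le 3\eta\sum_v d(v)x'_v\le 3\eta W^2 .$$

Since D(x/ξ) ≥ D(x\*/ξ), we get F(x) ≤ F(x\*) + 6ηW² = F(x\*) + 1/W. ∎

**The two special cases.** For p-norm flow diffusion, β is the source mass minus the sink capacity. Minimizing F is the dual of minimizing ‖f‖_p^p/p.

For ℓ₁-regularized PageRank with seed distribution s, the objective in degree-normalized variables is

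$$\frac{1-\alpha}{4}\sum_{vw\in E}(x_v-x_w)^2+\frac\alpha2\sum_v\deg(v)\,x_v^2-\alpha\sum_v\big(s_v-\rho\deg(v)\big)x_v,\qquad x\ge0.$$

This is F with q = 2, where the middle sum comes from arcs to t. The running time depends only polylogarithmically on α, ρ, the degrees and the accuracy.

## 7. Consequences for cuts

**Corollary 10 (local maximum flow).** Consider a directed graph with integer arc capacities u, source capacities b supported in K, and sink capacities a. Suppose a_v ≥ σd(v) for v ∉ K. In time Ô(vol(K) + B/σ) we can compute a maximum flow and a set S minimizing

u(arcs from S to V∖S) + a(S) + b(V∖S).

*Proof.* Make all arcs free, give each source a padding arc of cost 1, and apply Theorem 1. The flow on the free arcs is a maximum flow.

The vertices reachable in its residual graph from unsaturated sources form a minimum cut. All of them have saturated sinks, so they lie in Z_f. A graph search therefore finds them within the time bound. ∎

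**Corollary 11 (cut improvement).** Consider an undirected graph with positive integer weights and no isolated vertices. Let Vol denote the sum of weighted degrees. Let A be a nonempty seed set, and let γ ∈ (0,1] be rational with denominator at most W. In time Ô(Vol(A)/γ) we can exactly minimize

$$Q(S)=\frac{\mathrm{cut}(S)}{\mathrm{Vol}(S\cap A)-\gamma\,\mathrm{Vol}(S\setminus A)}$$

over the sets S for which the denominator is positive.

*Proof.* To test a value τ > 0, use the network of [OZ14]. Edge capacities are the weights divided by τ. Vertices of A have source capacity deg(v), and the others have sink capacity γ·deg(v).

The minimum cut is below Vol(A) exactly when some admissible S has Q(S) < τ. After clearing denominators, Corollary 10 applies with N = O(Vol(A)/γ). The possible values of Q are fractions with O(log(NW)) bits, so binary search finds an exact minimizer. ∎

If a set C has Vol(C∩A) ≥ δVol(C) with δ ≥ 2γ, the minimizer S satisfies

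cut(S)/Vol(S) ≤ Q(S) ≤ Q(C) ≤ (2/δ)·cut(C)/Vol(C).

This is the O(1/δ) guarantee of [OZ14], now in almost-linear time at every conductance.

**Corollary 12 (local edge connectivity).** Given a vertex x of an unweighted directed graph and integers k, ν ≥ 1, in time (kν)^{1+o(1)} we can do one of the following:

* find a set S ∋ x with fewer than k outgoing arcs and vol(S) ≤ kν;
* certify that no set S ∋ x with vol(S) ≤ ν has fewer than k outgoing arcs.

*Proof.* Here d(v) is one plus the out-degree. If d(x) > ν, give the certificate. Otherwise, following [NSY19], apply Corollary 10 with arc capacities ν, sink capacities d(v), and b_x = kν + 1.

A set containing x with volume at most ν and fewer than k outgoing arcs has cut value at most kν. Conversely, a set of cut value at most kν contains x, has volume at most kν, and has fewer than k outgoing arcs. ∎

**Limitations.** The factor N^{o(1)} is inherited from Facts A and B and is large, so these algorithms are not practical as they stand. If both tools had polylogarithmic overhead, all our bounds would become nearly linear.
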